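\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,esint,enumerate,geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\dm}{\,\mathrm{d}\mathfrak{m}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title{Two-sidedness of $p$-harmonic measure\\ in metric measure spaces}
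\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every $1<p<\infty$, the $p$-harmonic measures of three disjoint open sets have no common part.
For $p=2$ in Euclidean space this is Tsirelson's theorem on triple points; for $p\neq2$ it appears to be new even
there. The result holds in every Carnot group and in every infinitesimally Hilbertian PI space with the measure
contraction property, hence in all ${\sf RCD}(K,N)$ spaces with $N<\infty$. No regularity is required of the sets,
since we work with the Riesz measures of arbitrary nonnegative $p$-subsolutions with disjoint supports.
The theorem is the counterpart for $p>1$ of the two-sidedness property of sets of finite perimeter.
\end{abstract}

\section{Introduction}

A doubling space with a $1$-Poincar\'e inequality has the \emph{two-sidedness property} if the perimeter measures of any three
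disjoint sets of finite perimeter satisfy
\[
P(E_1,\cdot)\wedge P(E_2,\cdot)\wedge P(E_3,\cdot)=0,
\]
where $\wedge$ denotes the largest common minorant of measures. This property enters the decomposition theory
of \cite{BPR}. It is also the hypothesis under which Bonicatto, Lahti and Pasqualetto \cite{BLP} identify indecomposability with
connectedness in the $1$-fine topology. They record it for Riemannian manifolds, Carnot groups and ${\sf RCD}(K,N)$ spaces,
and ask whether it follows from a curvature bound as weak as the measure contraction property.

Whether a boundary can have three sides is a natural question in the potential theory of every exponent $1<p<\infty$, and there it is
difficult already in $\R^n$. Perimeter is replaced by \emph{$p$-harmonic measure}, the Riesz measure of a positive
$p$-harmonic function that vanishes on the boundary; see e.g.\ \cite{LNV}. The boundary need not be rectifiable, and three
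domains may share all of it, as the lakes of Wada do. For $p=2$, Bishop \cite{Bi} conjectured that the three harmonic measures
nevertheless have no common part. After partial results, see \cite{Bi,EFS}, this was proved by Tsirelson \cite{Ts} by means of
Brownian filtrations. Tolsa and Volberg \cite{TV} later found an analytic proof based on blow-ups, and a
caloric version is given in \cite{MP}. These proofs concern linear equations on smooth spaces.

In this paper we remove both restrictions. The terminology is explained in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $(X,d,\frm)$ be a Carnot group, or an infinitesimally Hilbertian PI space satisfying ${\sf MCP}(K,N)$ for some $K\in\R$ and
$N<\infty$. Let $1<p<\infty$, and let $u_1,u_2,u_3$ be nonnegative $p$-subsolutions in an open set $\Om\subset X$ such that
$u_iu_j=0$ a.e.\ for $i\neq j$. Then their Riesz measures satisfy
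\[
\mu_{u_1}\wedge\mu_{u_2}\wedge\mu_{u_3}=0.
\]
\end{theorem}

\begin{corollary}\label{cor:domains}
Let $X$, $p$ and $\Om$ be as above, and let $\Om_1,\Om_2,\ldots$ be disjoint open sets. For each $i$, let
$u_i\in N^{1,p}_{\loc}(\Om)$ be nonnegative, $p$-harmonic in $\Om\cap\Om_i$, and zero in $\Om\setminus\Om_i$.
Then the $p$-harmonic measures $\mu_{u_i}$ are concentrated on Borel sets $E_i$ such that no point belongs to three of the $E_i$.
\end{corollary}

The corollary applies to Green functions of bounded domains, with the poles removed from $\Om$. For $p=2$ in $\R^n$ this
gives Tsirelson's theorem. In Theorem \ref{thm:main} the sets $\{u_i>0\}$ need not be open, so that it also
applies to the quasiopen sets of fine potential theory.

To our knowledge, the theorem is new for $p\neq 2$ in $\R^n$, $n\ge3$, and for every $p$, including $p=2$, in ${\sf RCD}(K,N)$ spaces.
For $p=2$ and smooth vector fields there is also the probabilistic approach, and we claim no novelty in that case.
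We do not treat $p=1$, and we do not know whether infinitesimal Hilbertianity can be dropped.

At a point where the three measures are comparable, the differences $u_i-u_j$ are almost $p$-harmonic.
This observation goes back to \cite{KPT} and underlies \cite{TV}. For the Euclidean Laplacian, unique continuation then leads to a
contradiction. That tool is not at our disposal, and neither is a monotonicity formula. Instead we touch the common boundary with
a ball contained in one phase, and show that after a second blow-up a single phase fills the whole exterior of the ball.
This step is modelled on Caffarelli's lemma on linear behavior at regular free boundary points \cite[Chapter 11]{CS}.
Curvature enters through radial barriers and through an excess argument in the spirit of \cite{AG}. The outcome is that the product of the
suprema of the three functions decays faster than the dimension of the space allows.

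\subsection*{Structure of the paper}
Section \ref{sec:prelim} contains the definitions and the standard facts that we use. In Section \ref{sec:horo} we prove a rigidity
result for limits of $p$-harmonic functions, and in Section \ref{sec:three} we deduce that three phases cannot meet in a blow-up.
Theorem \ref{thm:main} and its corollary are derived in Section \ref{sec:main}. The changes needed in Carnot groups
are given in Section \ref{sec:Carnot}. The weak Harnack inequality on which Section \ref{sec:horo} rests is proved in
Section \ref{sec:Harnack}.

\section{Notation and definitions}\label{sec:prelim}

\subsection{Doubling and Poincar\'e inequality}

Let $(X,d)$ be a complete geodesic space with more than one point, and let $\frm$ be a Borel regular measure that is positive and
finite on balls. We write $B(x,r)$ for open balls, $\overline B(x,r)$ for closed balls, and $d_q:=d(q,\cdot)$.
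We call $X$ a \textbf{PI space} if there are $R_0,C_d,C_P>0$ such that
\begin{equation}\label{eq:PI}
\frm(B(x,2r))\le C_d\frm(B(x,r))
\quad\textrm{and}\quad
\fint_{B(x,r)}|u-u_{B(x,r)}|\dm\le C_Pr\fint_{B(x,r)}g\dm
\end{equation}
whenever $r\le R_0$ and $g$ is an upper gradient of $u\in L^1_{\loc}(X)$. In a geodesic space there is no loss in having the
same ball on both sides \cite[Theorem 4.39]{BB}. Only small scales matter, so we decrease $R_0$ whenever it is convenient.
The results that we quote from \cite{BB} remain valid at small scales, see \cite{BB2}. A PI space is proper.

Let $N^{1,p}$ be the Newton--Sobolev space. By Cheeger's theorem \cite{Ch}, there is a linear gradient $\nabla$, with values in a
measurable bundle of finite-dimensional normed spaces, such that $|\nabla u|$ is the minimal weak upper gradient of $u$.
It obeys the Leibniz and chain rules, and $\nabla u=0$ a.e.\ on $\{u=0\}$. For Lipschitz $u$, the function $|\nabla u|$ agrees a.e.\ with the
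pointwise Lipschitz constant $\lip u$. In particular $|\nabla d_q|=1$ a.e. The space is \textbf{infinitesimally Hilbertian} if
the norms of the bundle come from inner products $\langle\cdot,\cdot\rangle$.

Compactly supported Lipschitz functions $\Lip_c(U)$ are dense in $N_0^{1,p}(U)$ for open $U$. There is $\kappa>1$ such that
Newton--Sobolev functions vanishing outside $B=B(x,r)$, $r\le R_0$, satisfy
\begin{equation}\label{eq:Sobolev}
\Big(\fint_B|u|^{\kappa}\dm\Big)^{1/\kappa}\le Cr\fint_B|\nabla u|\dm,
\qquad
\fint_B|u|^p\dm\le Cr^p\fint_B|\nabla u|^p\dm;
\end{equation}
see \cite[Chapter 5]{BB}.

\subsection{Subsolutions and Riesz measures}

For $1<s<\infty$ let $A_s(\xi):=|\xi|^{s-2}\xi$, and let $A:=A_p$. Recall that
\begin{equation}\label{eq:monotone}
\begin{split}
\langle A_s(\xi)-A_s(\zeta),\xi-\zeta\rangle&\ge c(|\xi|+|\zeta|)^{s-2}|\xi-\zeta|^2,\\
|A_s(\xi)-A_s(\zeta)|&\le C(|\xi|+|\zeta|)^{s-2}|\xi-\zeta|.
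\end{split}
\end{equation}

\begin{definition}
A function $u\in N^{1,p}_{\loc}(\Om)$ is a \textbf{$p$-subsolution} if $\int\langle A(\nabla u),\nabla\varphi\rangle\dm\le0$
for all nonnegative $\varphi\in\Lip_c(\Om)$. Its \textbf{Riesz measure} is the Radon measure $\mu_u$ on $\Om$ given by
\[
\int\varphi\dd\mu_u=-\int\langle A(\nabla u),\nabla\varphi\rangle\dm,\qquad\varphi\in\Lip_c(\Om).
\]
If $-u$ is a $p$-subsolution, then $u$ is a \textbf{$p$-supersolution}. A continuous function that is both is \textbf{$p$-harmonic}.
\end{definition}

The following facts can be found in \cite[Chapters 7--9]{BB}; the dilation factors can be taken as stated by covering and chaining.
Let $r\le R_0$. A nonnegative $p$-subsolution $u$ is locally essentially bounded, and if $\overline B(x,2r)\subset\Om$, then
\begin{align}
\esssup_{B(x,r)}u&\le C\Big(\fint_{B(x,2r)}u^p\dm\Big)^{1/p},\label{eq:sup}\\
\fint_{B(x,3r/2)}|\nabla u|^p\dm&\le Cr^{-p}\Big(\esssup_{B(x,2r)}u\Big)^p.\label{eq:Cacc}
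\end{align}
Testing with a cutoff function and using \eqref{eq:Cacc}, we get
\begin{equation}\label{eq:Riesz bound}
\mu_u(B(x,r))\le C\,\frac{\frm(B(x,r))}{r^p}\Big(\esssup_{B(x,2r)}u\Big)^{p-1}.
\end{equation}
A nonnegative $p$-harmonic function $h$ in $B(x,2r)$ satisfies \textbf{Harnack's inequality}
$\sup_{B(x,r)}h\le C\inf_{B(x,r)}h$. Consequently $p$-harmonic functions satisfy scale-invariant interior H\"older estimates.
We also use the solvability of the Dirichlet problem with Sobolev data, and the comparison principle.

\subsection{The measure contraction property}

We refer to \cite{Oh} for the definition of ${\sf MCP}(K,N)$, and use only the following immediate consequence of it.
There is $C_0<\infty$ such that for every $q\in X$ one can find a measure $\pi$ on the constant speed geodesics
$\gamma\colon[0,1]\to X$ ending at $q$, with
\begin{equation}\label{eq:MCP}
(e_0)_\#\pi=\frm|_{B(q,R_0)}
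\quad\textrm{and}\quad
(e_t)_\#\pi\le(1+C_0t)\frm\quad\textrm{for }0\le t\le\tfrac12,
\end{equation}
where $e_t(\gamma):=\gamma_t$. Every ${\sf RCD}(K,N)$ space with $N<\infty$ is an infinitesimally Hilbertian PI space with the measure contraction
property \cite{Ra}. The Laplacian comparison below is well known, see \cite{Gi}; we include the short proof.

\begin{lemma}\label{lem:Laplacian}
Suppose \eqref{eq:MCP} holds. For every nonnegative $\varphi\in\Lip_c(B(q,R_0)\setminus\{q\})$,
\begin{equation}\label{eq:Laplacian}
\int\langle\nabla d_q,\nabla\varphi\rangle\dm\ge-C_0\int\frac{\varphi}{d_q}\dm.
\end{equation}
Consequently, for every $R>0$, the function $\Psi_R(d_q)$ is a $p$-supersolution in $B(q,R_0)\setminus\{q\}$, where
$\Psi_R(t):=\int_R^t\tau^{-C_0/(p-1)}\dd\tau$.
\end{lemma}
\begin{proof}
Let $B:=B(q,R_0)$ and $f:=d_q+s\varphi$ with $s>0$. The speed of $\gamma$ is $d_q(\gamma_0)=d_q(\gamma_\tau)/(1-\tau)$,
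and $\lip f$ is an upper gradient of $f$. Using \eqref{eq:MCP} twice, we get
\[
t\int_Bd_q\dm-sC_0t\int\varphi\dm
\le\int\big(f(\gamma_0)-f(\gamma_t)\big)\dd\pi
\le\int_0^t\frac{1+C_0\tau}{1-\tau}\dd\tau\int_B|\nabla f|\,d_q\dm.
\]
Divide by $t$ and let $t\to0$. Then subtract $\int_Bd_q\dm$, divide by $s$ and let $s\to0$. This gives
$\int d_q\langle\nabla d_q,\nabla\varphi\rangle\dm\ge-C_0\int\varphi\dm$, and \eqref{eq:Laplacian} follows on replacing $\varphi$ by $\varphi/d_q$.
For the last claim, note that $A(\nabla\Psi_R(d_q))=d_q^{-C_0}\nabla d_q$ and apply \eqref{eq:Laplacian} to $d_q^{-C_0}\varphi$.
\end{proof}

\subsection{Blow-up sequences}

A \textbf{blow-up sequence} is a sequence of pointed spaces
\[
X_k=(X,d_k,\frm_k,x_k),\qquad d_k:=d/r_k,\quad\frm_k:=\frm/\frm(B(x_k,r_k)),\quad r_k\to0.
\]
All the estimates above hold in $X_k$ with the same constants and with $R_0/r_k$ in place of $R_0$.
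By Gromov's compactness theorem, a subsequence converges in the pointed Gromov--Hausdorff sense to a proper geodesic space $(Y,d,o)$.
Functions $f_k$ on $X_k$ converge to $f$ on $U\subset Y$ if $f_k(z_k)\to f(z)$ whenever $z_k\to z\in U$. No measure on $Y$ will be needed.

\begin{definition}
Let $0<L\le\infty$. A function $H$ on $B(o,L)\subset Y$ is a \textbf{harmonic limit} if it is the limit of functions $H_k$
which, for each $L'<L$ and all large $k$, are $p$-harmonic in $B(x_k,L')\subset X_k$.
\end{definition}

By the H\"older estimates, every locally uniformly bounded sequence of such functions $H_k$ has a convergent subsequence.
If $H$ is a harmonic limit, $H(z)=0$ and $\overline B(z,3r)\subset B(o,L)$, then
\begin{equation}\label{eq:balance}
\sup_{B(z,r)}H^+\le C\sup_{B(z,3r)}H^-
\quad\textrm{and}\quad
\sup_{B(z,r)}H^-\le C\sup_{B(z,3r)}H^+.
\end{equation}
To see the first inequality, apply Harnack's inequality to $H_k+\sup_{B(z,3r)}H^-+\eps$; the second is symmetric.
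Since balls are connected, it follows that
\begin{equation}\label{eq:minimum principle}
\textrm{a nonnegative harmonic limit that has a zero vanishes identically.}
\end{equation}

\subsection{Motivating examples}

\begin{example}
In $\R^n$ the functions $x_1^+$ and $x_1^-$ have the same Riesz measure, namely the surface measure of $\{x_1=0\}$.
Thus two sides do occur.
\end{example}

\begin{example}
Glue three half-lines at a point $o$ and equip the result with the length measure. This is the spider of \cite[Section 5]{BLP}, an
infinitesimally Hilbertian PI space. Let $u_i$ be equal to $d_o$ on the $i$-th half-line and to zero elsewhere.
Then $\mu_{u_i}=\delta_o$ for $i=1,2,3$ and every $p$. Thus Theorem \ref{thm:main} needs a geometric hypothesis beyond \eqref{eq:PI}.
\end{example}

\textbf{Standing assumptions:} From now on $1<p<\infty$ and $X$ is an infinitesimally Hilbertian PI space.
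In Proposition \ref{prop:contact} and in Section \ref{sec:three} we assume in addition that \eqref{eq:MCP} holds.

\section{Touching a horofunction from below}\label{sec:horo}

The difference between a distance function and a $p$-harmonic function is an approximate supersolution of an equation
that does not degenerate, because the distance function has unit gradient. We exploit this through the following
weak Harnack inequality, whose proof is given in Section \ref{sec:Harnack}.

\begin{theorem}\label{thm:Harnack}
Let $1<s<\infty$, $0<\delta\le1$ and $4r\le R_0$. Let $f\in N^{1,s}(B(x,4r))$ be continuous and nonnegative, let $\xi$ be a
measurable section with $|\xi|=1$ a.e., and set $V:=A_s(\xi)-A_s(\xi-\nabla f)$. Suppose that
\begin{equation}\label{eq:super}
\int\langle V,\nabla\varphi\rangle\dm\ge-\frac{\delta}{r}\int\varphi\dm
\quad\textrm{for all nonnegative }\varphi\in\Lip_c(B(x,4r)).
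\end{equation}
\begin{enumerate}[(i)]
\item For every $a\in(0,1)$ there is $\delta_0=\delta_0(a,s,C_d,C_P)>0$ with the following property. If $\delta\le\delta_0$ and
$\frm(\{f\ge ar\}\cap B(x,r))\ge a\,\frm(B(x,r))$, then $f\ge\delta_0r$ in $B(x,r)$.
\item If $f<\delta r$ in $B(x,4r)$, then $\fint_{B(x,r)}|V|\dm\le C\delta$, where $C=C(s,C_d)$.
\end{enumerate}
\end{theorem}

Note that $V=\nabla f$ when $s=2$. The next result is where the curvature assumption rules out a third side.

\begin{proposition}\label{prop:contact}
Let $X_k\to(Y,d,o)$ be a blow-up sequence, and let $q_k\in X_k$ satisfy $d_k(q_k,x_k)\to\infty$ and $r_kd_k(q_k,x_k)\to0$.
Suppose that
\[
g_k:=d_k(q_k,\cdot)-d_k(q_k,x_k)+1
\]
converges to $g$. Let $w$ be a harmonic limit on $Y$ such that $w\le g$ on $\{g>0\}$ and $w(o)=1$. Then $w=g$ on $\{g>0\}$.
\end{proposition}
\begin{proof}
Let $w_k\to w$ be $p$-harmonic approximations and set $V_k:=\nabla g_k-A(\nabla w_k)$. By Lemma \ref{lem:Laplacian}, for each fixed $L$
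there are $\delta_k\to0$ such that
\begin{equation}\label{eq:Vk}
\int\langle V_k,\nabla\varphi\rangle\dm_k=\int\langle\nabla g_k,\nabla\varphi\rangle\dm_k\ge-\delta_k\int\varphi\dm_k
\end{equation}
for all nonnegative $\varphi\in\Lip_c(B(x_k,L))$; the equality holds for $\varphi$ of any sign.
The function $g$ is $1$-Lipschitz and $g(o)=1$. The contact set
\[
Z:=\{y\in Y\colon w(y)=g(y)>0\}
\]
contains $o$ and is relatively closed in $\{g>0\}$.
\medskip

\textbf{Step 1: if $z\in Z$, then $B(z,g(z)/10)\subset Z$.}
Let $r:=g(z)/10$ and $z_k\to z$. Since $g-w\ge0$ on $\overline B(z,5r)$, there are $\eps_k\to0$ such that
\[
f_k:=g_k-w_k+\eps_k\ge0\quad\textrm{in }B(z_k,4r).
\]
With $s=p$ and $\xi=\nabla g_k$, the field $V$ of Theorem \ref{thm:Harnack} associated with $f_k$ is $V_k$.
Suppose that $g-w$ were positive at some point of $B(z,r)$. Then for large $k$ the function $f_k$ would exceed a fixed positive number on a ball
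of fixed radius contained in $B(z_k,r)$. By doubling, \eqref{eq:Vk} and Theorem \ref{thm:Harnack}(i), the numbers $f_k(z_k)$
would be bounded away from zero. This is impossible, since they tend to $g(z)-w(z)=0$.
\medskip

\textbf{Step 2: there are $y_i\in Z$ with $d(o,y_i)=g(y_i)-1\to\infty$.}
Let $\rho:=1/50$, and let $z\in Z$ with $g(z)\ge1$. We claim that
\begin{equation}\label{eq:ascent}
\max_{\overline B(z,\rho)}g=g(z)+\rho.
\end{equation}
By Step 1, $f_k\to0$ uniformly in $B(z_k,4\rho)$, and so Theorem \ref{thm:Harnack}(ii) gives
\begin{equation}\label{eq:Vk small}
\int_{B(z_k,\rho)}|V_k|\dm_k\to0.
\end{equation}
If \eqref{eq:ascent} fails, then the maximum is at most $g(z)+(1-3\tau)\rho$ for some $\tau\in(0,1/3)$. In $B(z_k,\rho)$ define
\[
\varphi_k:=\big(g_k-g_k(z_k)+\tau\rho-(1-\tau)d_k(z_k,\cdot)\big)^+.
\]
For large $k$ this function vanishes where $d_k(z_k,\cdot)\ge(1-\tau/4)\rho$, so we may extend it by zero to get an element of $\Lip_c(B(z_k,\rho))$.
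It is positive in $B(z_k,\tau\rho/2)$, and $|\nabla\varphi_k|\le2$.
Moreover $\langle\nabla g_k,\nabla\varphi_k\rangle\ge1-(1-\tau)=\tau$ a.e.\ on $\{\varphi_k>0\}$. By the equality in \eqref{eq:Vk},
\[
\tau\,\frm_k(B(z_k,\tau\rho/2))\le\int\langle V_k,\nabla\varphi_k\rangle\dm_k\le2\int_{B(z_k,\rho)}|V_k|\dm_k.
\]
The left-hand side is bounded away from zero by doubling, which contradicts \eqref{eq:Vk small}. This proves \eqref{eq:ascent}.

By Step 1, a point realizing the maximum in \eqref{eq:ascent} again belongs to $Z$. Starting from $y_0=o$, we thus find $y_i\in Z$ with
$g(y_i)=1+i\rho$ and $d(o,y_i)\le i\rho$. As $g$ is $1$-Lipschitz, $d(o,y_i)=i\rho$.
\medskip

\textbf{Step 3: $Z=\{g>0\}$.}
The ball $B(y_i,g(y_i))$ is a connected subset of $\{g>0\}$ that meets $Z$. By Step 1 it is contained in $Z$.
Suppose that $g(z)>0$ and $z\notin Z$. Then $d(y_i,z)\ge g(y_i)$ for every $i$. Thus the excess
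\[
e^i:=g+d(y_i,\cdot)-g(y_i)
\]
satisfies $e^i(o)=0$ and $e^i(z)\ge g(z)$. Take $y_{i,k}\to y_i$ and $z_k\to z$. The functions
\[
e^i_k:=g_k+d_k(y_{i,k},\cdot)-g_k(y_{i,k})
\]
are nonnegative and $2$-Lipschitz, and they converge to $e^i$. Let $L:=d(o,z)+g(z)$. For large $k$ we have $e^i_k\ge g(z)/4$ on
$B(z_k,g(z)/4)\subset B(x_k,L)$. Hence the measure hypothesis of Theorem \ref{thm:Harnack}(i) holds in $B(x_k,L)$ with a constant $a$ that is
independent of $i$ and $k$. Let $\delta_0$ correspond to $a$ and $s=2$.

Apply Lemma \ref{lem:Laplacian} at both $q_k$ and $y_{i,k}$. If $i$ is fixed large enough, then for all large $k$ the function $e^i_k$
satisfies \eqref{eq:super} with $s=2$, $r=L$ and $\delta=\delta_0$. Therefore $e^i_k(x_k)\ge\delta_0L$.
This contradicts $e^i_k(x_k)\to e^i(o)=0$.
\end{proof}

\section{Three phases cannot meet}\label{sec:three}

The following statement takes the place of unique continuation.

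\begin{proposition}\label{prop:three}
Let $X_k\to(Y,d,o)$ be a blow-up sequence, and let $H,G$ be harmonic limits in $B(o,10)$ such that
\begin{equation}\label{eq:phases}
H^+=G^+\quad\textrm{and}\quad H^-G^-=0.
\end{equation}
If $H$ is positive at some point of $\overline B(o,1)$, then it is positive at every point of $\overline B(o,1)$.
\end{proposition}
\begin{proof}
Set $v_1:=H^+=G^+$, $v_2:=H^-$ and $v_3:=G^-$. At each point at most one of these functions is nonzero, and
$H=v_1-v_2$, $G=v_1-v_3$. Suppose that $v_1$ has both a zero and a positive value in $\overline B(o,1)$.
\medskip

\textbf{Step 1: a touching ball.}
Take $q\in\overline B(o,1)$ with $v_1(q)>0$. Let $z$ be a zero of $v_1$ nearest to $q$, and set $R:=d(q,z)\le2$ and
\[
F:=d_q-R.
\]
Then $v_1>0$ on $\{F<0\}$. By continuity $v_2=v_3=0$ on $\{F\le0\}$, and in particular $H(z)=0$.

Choose $c>0$ so small that $-H\le c\Psi_R(d_q)$ on the boundary spheres of the annulus $\{R/2<d_q<R\}$.
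Choose $C$ so large that $-H\le C\Psi_R(d_q)$ on those of $\{R<d_q<2R\}$. Both inequalities extend to the respective annuli.
Indeed, up to an arbitrarily small additive constant they hold on the corresponding spheres in $X_k$, where Lemma \ref{lem:Laplacian} and the
comparison principle apply. With new constants, we obtain in a neighborhood of $z$
\begin{equation}\label{eq:barriers}
H\ge-cF\ \textrm{ on }\{F\le0\},\qquad v_2\le CF^+.
\end{equation}

\textbf{Step 2: the slope of the second phase.}
Moving from $z$ towards $q$ and using \eqref{eq:barriers}, we see that $\sup_{B(z,r)}v_1\ge cr/4$ for small $r$.
By \eqref{eq:balance}, $\sup_{B(z,3r)}v_2\ge c'r$ for some $c'>0$. Since $v_2$ is positive only on $\{F>0\}$, and $F$ is Lipschitz with $F(z)=0$,
we conclude from this and \eqref{eq:barriers} that
\[
\alpha:=\limsup_{y\to z,\ F(y)>0}\frac{v_2(y)}{F(y)}\in(0,\infty).
\]
Choose $y_j\to z$ with $t_j:=F(y_j)>0$, $v_2(y_j)>0$ and $v_2(y_j)/t_j\to\alpha$. For every fixed $L$, the definition of $\alpha$ gives
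\begin{equation}\label{eq:slope}
v_2\le(\alpha+o(1))F^+\quad\textrm{in }B(y_j,Lt_j)\textrm{ as }j\to\infty.
\end{equation}
In particular $v_2/t_j$ is bounded on these balls, uniformly for large $j$.
Moving from $y_j$ towards $q$, we find a zero of $H$ within distance $2t_j$ of $y_j$. By \eqref{eq:balance}, the functions $v_1/t_j$
are therefore also bounded on $B(y_j,Lt_j)$ for every fixed $L$. Finally $G(y_j)=0$, because $v_2(y_j)>0$, and so \eqref{eq:balance} gives the same
for $v_3/t_j$.
\medskip

\textbf{Step 3: the second blow-up.}
Consider the pointed spaces $(Y,d/t_j,y_j)$ with the functions
\[
H/(\alpha t_j),\qquad G/(\alpha t_j),\qquad F/t_j.
\]
After passing to a subsequence, we may assume that $jt_j\to0$. For each $j$, approximate these data on the ball of radius $j$, within $1/j$,
by the corresponding rescaled data on $X_k$ with $k=k(j)\ge j$. This produces a new blow-up sequence. By Step 2, a subsequence
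converges to a space $(Y',d,o')$, and the three functions converge to harmonic limits $H',G'$ on $Y'$ and to a function $g$.
Since $d(q,y_j)/t_j\to\infty$, the function $g$ is of the form considered in Proposition \ref{prop:contact}.

The limits again satisfy \eqref{eq:phases}; denote their phases by $v_1',v_2',v_3'$. By \eqref{eq:slope} and the choice of $y_j$,
\[
v_2'\le g^+\quad\textrm{and}\quad v_2'(o')=g(o')=1.
\]
Moreover $v_3'=0$ on $\{g<0\}$. Descending along geodesics towards $q$ shows that $\{g<0\}$ is nonempty and dense in $\{g\le0\}$.
Hence $v_3'=0$ on $\{g\le0\}$.

Proposition \ref{prop:contact}, applied to $w=-H'$, shows that $v_2'=g$ on $\{g>0\}$. No room is left for the third phase, and so
$v_3'\equiv0$. Then $v_1'=G'$ is a nonnegative harmonic limit vanishing at $o'$, and $v_1'\equiv0$ by \eqref{eq:minimum principle}.
But now $v_2'=-H'$ is a nonnegative harmonic limit that vanishes on $\{g\le0\}$ and equals $1$ at $o'$.
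This contradicts \eqref{eq:minimum principle}.
\end{proof}

\section{The Riesz measures have no common part}\label{sec:main}

In this section the geometry of $X$ is used only through the conclusion of Proposition \ref{prop:three}.
Given $u_1,u_2,u_3$ as in Theorem \ref{thm:main} and a point $x$, we write
\[
\mu_i:=\mu_{u_i},\qquad S_i(r):=\esssup_{B(x,r)}u_i,\qquad Q(r):=S_1(r)S_2(r)S_3(r).
\]

\begin{proposition}\label{prop:decay}
For every $T>1$ there are $\eps,r_0>0$, depending only on $X$, $p$ and $T$, with the following property.
If $r\le r_0$, $\overline B(x,100r)\subset\Om$, and
\begin{equation}\label{eq:close}
|\mu_i-\mu_j|(B(x,10r))\le\eps\,\frac{\frm(B(x,r))}{r^p}\max_lS_l(100r)^{p-1}\quad\textrm{for all }i,j,
\end{equation}
then $Q(r/2)\le Q(100r)/T$.
\end{proposition}
\begin{proof}
Suppose not. Then there are counterexamples with $\eps\to0$ and $r=r_k\to0$, and we regard them as functions on a blow-up sequence $X_k\to(Y,d,o)$.
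We omit the index $k$ from $u_i$, $\mu_i$ and $S_i$. After relabeling the functions and multiplying them by a common constant, we have
\[
\max_lS_l(100)=S_1(100)=1,\qquad|\mu_i-\mu_j|(B)\to0,\quad\textrm{where }B:=B(x_k,10).
\]
Since each $S_i$ is nondecreasing, the failure of the conclusion implies
\begin{equation}\label{eq:no decay}
S_i(1/2)>S_i(100)/T\quad\textrm{for }i=1,2,3.
\end{equation}

Let $h:=u_1-u_2$. At almost every point one of $\nabla u_1,\nabla u_2$ vanishes, so that $A(\nabla h)=A(\nabla u_1)-A(\nabla u_2)$. Hence
\begin{equation}\label{eq:almost harmonic}
\Big|\int\langle A(\nabla h),\nabla\varphi\rangle\dm_k\Big|\le\Vert\varphi\Vert_\infty|\mu_1-\mu_2|(B)
\end{equation}
for $\varphi\in\Lip_c(B)$. By density and truncation the same is true for bounded $\varphi\in N_0^{1,p}(B)$.

Let $H_k$ be the $p$-harmonic function in $B$ with $h-H_k\in N_0^{1,p}(B)$. Then $|H_k|\le1$.
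By \eqref{eq:Cacc} and minimality, the $p$-energies of $h$ and $H_k$ in $B$ are uniformly bounded. Taking $\varphi=h-H_k$ in \eqref{eq:almost harmonic}, we get
\[
\int_B\langle A(\nabla h)-A(\nabla H_k),\nabla h-\nabla H_k\rangle\dm_k\le2|\mu_1-\mu_2|(B)\to0.
\]
By \eqref{eq:monotone}, together with H\"older's inequality if $p<2$, we have $\Vert\nabla(h-H_k)\Vert_{L^p(B)}\to0$.
By \eqref{eq:Sobolev}, also $\Vert h-H_k\Vert_{L^p(B)}\to0$. Define $G_k$ in the same way from $u_1-u_3$. Then the $L^p(B)$-norms of
\begin{equation}\label{eq:Lp}
H_k^+-u_1,\qquad H_k^--u_2,\qquad G_k^+-u_1,\qquad G_k^--u_3
\end{equation}
tend to zero, and hence so do those of $H_k^+-G_k^+$ and $H_k^-G_k^-$. The last two functions are locally equicontinuous, so by doubling they tend to zero
locally uniformly. Along a subsequence, $H_k$ and $G_k$ thus converge to harmonic limits $H,G$ in $B(o,10)$ that satisfy \eqref{eq:phases}.

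By \eqref{eq:no decay} and \eqref{eq:sup}, the norm of $u_1$ in $L^p(B(x_k,1))$ is bounded away from zero. By \eqref{eq:Lp}, $H$ is then positive somewhere
in $\overline B(o,1)$, and by Proposition \ref{prop:three} it is positive on this whole compact set.
Thus $H_k\ge c>0$ in $B(x_k,1)$ for large $k$. As $u_1=0$ a.e.\ on $\{u_2>0\}$, it follows from \eqref{eq:Lp} that
\[
\frm_k(\{u_2>0\}\cap B(x_k,1))\to0.
\]
Now \eqref{eq:sup} gives $S_2(1/2)\le o(1)S_2(100)$, in contradiction with \eqref{eq:no decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use Proposition \ref{prop:decay}. For Carnot groups, the required conclusion of Proposition \ref{prop:three} is verified in Section \ref{sec:Carnot}.

By doubling there is $D<\infty$ such that every subset of a given compact set is covered by at most $Cr^{-D}$ balls of radius $r\le R_0$
centered in the subset. Fix $M$ with
\[
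M(p-1)-3p\ge3(D+1).
\]
Let $\eps$ be given by Proposition \ref{prop:decay} for $T=200^M$, and let $\eps'>0$ be small, depending only on $\eps$ and the constants of the space.

Suppose that $\mu:=\mu_1\wedge\mu_2\wedge\mu_3\neq0$. The densities $\mathrm d\mu_i/\mathrm d\mu$ are positive and finite $\mu$-a.e.
Hence there is a compact set $E\subset\Om$ with $\mu(E)>0$ on which each $\mu_i$ is absolutely continuous with respect to $\mu$, with density in
an interval $[c_i,(1+\eps')c_i]$, $c_i>0$. Let $\sigma:=\mu|_E$ and replace $u_i$ by $c_i^{-1/(p-1)}u_i$. Then
\begin{equation}\label{eq:sigma}
\sigma\le\mu_i|_E\le(1+\eps')\sigma\quad\textrm{for }i=1,2,3.
\end{equation}

Let $\nu:=\sum_i\mu_i|_{\Om\setminus E}$. We claim that for $\sigma$-a.e.\ $x$,
\begin{equation}\label{eq:density}
\nu(B(x,s))\le\eps'\sigma(B(x,5s))\quad\textrm{for all sufficiently small }s.
\end{equation}
Let $U\Subset\Om$ be an open set containing $E$. Every point of $E$ at which \eqref{eq:density} fails is the center of a ball $B\subset U$ of radius at most $R_0$ with
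$\nu(B)>\eps'\sigma(5B)$. By the $5r$-covering lemma, the set of such points has outer $\sigma$-measure at most $\nu(U)/\eps'$.
Since $\nu(E)=0$, we can make $\nu(U)$ arbitrarily small, and the claim follows.

Fix $x\in E$ satisfying \eqref{eq:density}. For all small $r$, we get from \eqref{eq:sigma} and \eqref{eq:density} that
\[
|\mu_i-\mu_j|(B(x,10r))\le\eps'\sigma(B(x,10r))+\nu(B(x,10r))\le2\eps'\sigma(B(x,50r)).
\]
On the other hand, by \eqref{eq:sigma}, \eqref{eq:Riesz bound} and doubling,
\begin{equation}\label{eq:sigma bound}
\sigma(B(x,50r))\le C\,\frac{\frm(B(x,r))}{r^p}S_l(100r)^{p-1}\quad\textrm{for each }l=1,2,3.
\end{equation}
If $2C\eps'\le\eps$, then \eqref{eq:close} holds for all small $r$. Iterating Proposition \ref{prop:decay}, we find that
$Q(r)\le C_xr^M$ for small $r$. Multiplying the three inequalities \eqref{eq:sigma bound} and recalling the choice of $M$, we obtain, with a new constant,
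\[
\sigma(B(x,r))\le C_xr^{D+1}\quad\textrm{for all small }r.
\]

Thus $\sigma$ is concentrated on the union of the sets
\[
E_n:=\{x\in E\colon\sigma(B(x,r))\le nr^{D+1}\textrm{ for all }r<1/n\}.
\]
Covering $E_n$ by $Cr^{-D}$ balls centered in it gives $\sigma(E_n)\le Cnr$ for every small $r$.
Hence $\sigma=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:domains}]
Let $\varphi\in\Lip_c(\Om)$ be nonnegative and let $t>0$. The function $\varphi\min\{u_i/t,1\}$ belongs to $N_0^{1,p}(\Om\cap\Om_i)$ and has compact
support in $\Om$, so it is an admissible test function for $u_i$. Dropping a nonnegative term, we get
\[
\int\min\{u_i/t,1\}\langle A(\nabla u_i),\nabla\varphi\rangle\dm\le0.
\]
Letting $t\to0$ shows that $u_i$ is a $p$-subsolution in $\Om$. Take a finite measure $\omega$ with $\mu_{u_i}\ll\omega$ for all $i$, and let
$E_i:=\{\mathrm d\mu_{u_i}/\mathrm d\omega>0\}$. By Theorem \ref{thm:main}, the intersection of any three of these sets is $\omega$-negligible.
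It remains to remove these countably many intersections.
\end{proof}

\section{Carnot groups}\label{sec:Carnot}

Let $\mathbb G$ be a Carnot group with the Carnot--Carath\'eodory distance and the Haar measure, identified with $\R^n$ by exponential coordinates.
Let $W_1,\ldots,W_m$ be an orthonormal basis of left-invariant horizontal vector fields. Then $\mathbb G$ is an infinitesimally Hilbertian PI space with
$\nabla u=(W_1u,\ldots,W_mu)$, see \cite[Section 11]{HaK}. The measure contraction property may fail \cite{BR}, so we replace
metric balls by Euclidean ones. Every rescaling of $\mathbb G$ is isomorphic to $\mathbb G$. Thus $Y=\mathbb G$, and harmonic limits are simply
locally uniform limits of $p$-harmonic functions.

We use Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo}. Let $E$ be relatively closed in an open set $U\subset\R^n$, and let $W$ be a smooth vector field.
Suppose that, for every open Euclidean ball in $U\setminus E$, the field $W$ is tangent to the boundary sphere at all points of $E$ on that sphere.
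Then every integral curve of $W$ in $U$ that meets $E$ is contained in $E$.

\begin{proposition}
The conclusion of Proposition \ref{prop:three} holds in every Carnot group.
\end{proposition}
\begin{proof}
We keep the notation of that proof and again argue by contradiction.
The set $E:=\{v_1=0\}\cap B(o,2)$ is a nonempty, proper, relatively closed subset of the connected open set $B(o,2)$.
By the Chow--Rashevskii theorem it is not invariant under the flows of all the $W_l$. Bony's theorem thus gives a Euclidean ball $B_0\subset\{v_1>0\}$ and a point
$z\in E\cap\partial B_0$ at which some $W_l$ is transversal to $\partial B_0$. Shrinking $B_0$, we can assume that $v_1>0$ on $\overline{B_0}\setminus\{z\}$.
Write $B_0=\{F<0\}$ with a quadratic polynomial $F$, normalized so that $|\nabla F(z)|=1$.

Let $U$ be a small neighborhood of $z$ in which $|\nabla F|\ge1/2$, and let $\psi:=1-e^{-\Lambda F}$. For large $\Lambda$,
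\[
\operatorname{div}A(\nabla\psi)=(\Lambda e^{-\Lambda F})^{p-1}\big(\operatorname{div}A(\nabla F)-\Lambda(p-1)|\nabla F|^p\big)\le0\quad\textrm{in }U.
\]
We have $H\ge0$ on $\overline{B_0}$, and $H>0$ on the compact set $\overline{B_0}\cap\partial U$. Therefore $-H\le c\psi$ on $\partial(U\cap B_0)$ for small $c>0$,
and $-H\le C\psi$ on $\partial(U\setminus\overline{B_0})$ for large $C$. The comparison principle gives \eqref{eq:barriers}.

Let $W$ be the unit left-invariant horizontal field that equals $\nabla F(z)$ at $z$. Near $z$, the function $F$ decreases at rate at least $1/2$
along the integral curves of $-W$. Step 2 of the proof of Proposition \ref{prop:three} goes through with these curves in place of the geodesics towards $q$.

In Step 3, since $F$ is smooth, the rescaled functions $F/t_j$ converge to the function $g$ that is affine in the first layer coordinates and satisfies
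$g(o')=1$ and $\nabla g=W$. It is $p$-harmonic and $|\nabla g|=1$. So Step 1 of the proof of Proposition \ref{prop:contact} applies with $g_k=g$,
and shows that the set where $-H'=g>0$ is open. The half-space $\{g>0\}$ is connected, and hence $v_2'=g$ on $\{g>0\}$.
The last paragraph of the proof of Proposition \ref{prop:three} now gives the same contradiction.
\end{proof}

\section{Weak Harnack inequality}\label{sec:Harnack}

It remains to prove Theorem \ref{thm:Harnack}. We use De Giorgi's method, with the growth function
\[
\Phi(t):=t^2(1+t)^{s-2}.
\]
Let $s_-:=\min\{s,2\}>1$ and $s_+:=\max\{s,2\}$. Then
\begin{equation}\label{eq:Phi}
M^{s_-}\Phi(t)\le\Phi(Mt)\le M^{s_+}\Phi(t)\quad\textrm{for }M\ge1,
\end{equation}
and in particular $\Phi(t)/t$ is increasing.

\begin{proof}[Proof of Theorem \ref{thm:Harnack}]
By scaling, we can assume that $r=1$ and $\frm(B_1)=1$, where $B_\rho:=B(x,\rho)$.
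Since $|\xi|=1$, the quantity $|\xi|+|\xi-\nabla f|$ is comparable to $1+|\nabla f|$. By \eqref{eq:monotone},
\begin{equation}\label{eq:structure}
\langle V,\nabla f\rangle\ge c\,\Phi(|\nabla f|),\qquad|V|\le C\,\frac{\Phi(|\nabla f|)}{|\nabla f|}.
\end{equation}

\textbf{Step 1: the energy estimate.}
Let $\delta\le k\le1$, $L\ge1$ and $\rho+1/L\le3$, and set $E:=\{f<k\}\cap B_{\rho+1/L}$.
Take an $L$-Lipschitz function $0\le\eta\le1$ that equals $1$ in $B_\rho$ and vanishes outside $B_{\rho+1/L}$.
By density we can test \eqref{eq:super} with $\eta^{s_+}(k-f)^+$. Writing $t=|\nabla f|$, we get
\[
\int_E\eta^{s_+}\Phi(t)\dm\le C\int_E\eta^{s_+-1}kL\,\frac{\Phi(t)}{t}\dm+C\delta k\,\frm(E).
\]
Let $M\ge1$. Distinguishing the cases $\eta t\ge MkL$ and $\eta t<MkL$, and using \eqref{eq:Phi} in the second, we have
\[
\eta^{s_+-1}kL\,\frac{\Phi(t)}{t}\le\frac1M\eta^{s_+}\Phi(t)+M^{s_+-1}\Phi(kL).
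\]
For large $M$ the first term can be absorbed. Also $\delta k\le k^2\le2\Phi(kL)$. Hence
\begin{equation}\label{eq:energy}
\int_{\{f<k\}\cap B_\rho}\Phi(|\nabla f|)\dm\le C\Phi(kL)\frm(E).
\end{equation}
Next, $t\le\lambda+\lambda\Phi(t)/\Phi(\lambda)$ for all $t,\lambda>0$. Take $\lambda=MkL$, where $M\ge1$ is again arbitrary.
By \eqref{eq:energy} and \eqref{eq:Phi}, every measurable set $E'\subset\{f<k\}\cap B_\rho$ satisfies
\begin{equation}\label{eq:L1}
\int_{E'}|\nabla f|\dm\le CkL\big(M\frm(E')+M^{1-s_-}\frm(E)\big).
\end{equation}

\textbf{Step 2: proof of (ii).}
Use \eqref{eq:energy} with $k=\delta$ and $\rho=L=1$. Since $\Phi(t)/t\le\Phi(\delta)/\delta+\Phi(t)/\delta$, we get from \eqref{eq:structure} that
$\int_{B_1}|V|\dm\le C\Phi(\delta)/\delta\le C\delta$.
\medskip

\textbf{Step 3: low levels have small measure.}
We turn to (i). Let $k_j:=2^{-j}a$. Let $J\ge1$ be an integer to be chosen, and assume that $\delta\le k_J/2$.
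The sets $E_j:=\{k_{j+1}<f<k_j\}\cap B_2$ are disjoint, so $\frm(E_j)\le C/J$ for some $0\le j<J$.
The truncation of $f$ to the interval $[k_{j+1},k_j]$ equals $k_j$ on a subset of $B_2$ of measure at least $a$.
Applying the Poincar\'e inequality \eqref{eq:PI} to it, and then \eqref{eq:L1} with $k=k_j$, $\rho=2$, $L=1$ and $M=\sqrt J$, we get
\[
ak_j\,\frm(\{f\le k_{j+1}\}\cap B_2)\le C\int_{E_j}|\nabla f|\dm\le Ck_j\big(J^{-1/2}+J^{(1-s_-)/2}\big).
\]
Thus
\begin{equation}\label{eq:shrink}
\frm(\{f<k_J\}\cap B_2)\le\frac Ca\big(J^{-1/2}+J^{(1-s_-)/2}\big).
\end{equation}

\textbf{Step 4: iteration.}
Let $h:=k_J$, and for $i\ge0$ define
\[
h_i:=\tfrac12(1+2^{-i})h,\qquad\rho_i:=1+2^{-i},\qquad a_i:=\frm(\{f<h_i\}\cap B_{\rho_i}).
\]
Let $L:=2^{i+2}$ and $\rho:=\rho_i-1/L$. Take an $L$-Lipschitz function $0\le\zeta\le1$ that equals $1$ in $B_{\rho_{i+1}}$ and vanishes outside $B_\rho$.
Apply \eqref{eq:Sobolev} to $\zeta(h_i-f)^+$, and then \eqref{eq:L1} with $k=h_i$ and $M=1$. This gives
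\[
2^{-i-2}h\,a_{i+1}^{1/\kappa}\le C\int_{\{f<h_i\}\cap B_\rho}|\nabla f|\dm+CLh\,a_i\le C2^ih\,a_i,
\]
that is, $a_{i+1}\le C4^{i\kappa}a_i^{\kappa}$. Since $\kappa>1$, this forces $a_i\to0$ as soon as $a_0$ is smaller than a constant depending only on $s$, $C_d$ and $C_P$.
By \eqref{eq:shrink}, that is the case for a suitable $J=J(a,s,C_d,C_P)$. Then $f\ge h/2$ a.e.\ in $B_1$, and hence everywhere in $B_1$ by continuity.
This proves (i) with $\delta_0:=k_J/2$.
\end{proof}

\end{document}
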